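\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lda}{\lambda}
\newcommand{\Sg}{\Sigma}
\newcommand{\hS}{\widehat\Sigma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{sing}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
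\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Space-time rectifiability for harmonic map flows]{Space-Time Rectifiability of the Singular Strata of Harmonic Map Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the stratification of harmonic map flows by the symmetries of their tangent measures. Fu, Wang, Wu and Zhang proved that the spatial strata are rectifiable at each fixed time. We prove that the whole $k$-th space-time stratum is parabolically $k$-rectifiable, and that at almost every point of it all tangent measures have the same symmetries. The quantitative strata satisfy the Naber--Valtorta volume bound up to a power of $|\log r|$, and an explicit suitable solution shows that the bound without a logarithm is false. For targets without harmonic $2$-spheres we obtain the endpoint estimate $\na u\in L^{4,\infty}$ in space-time. The positive results hold for Chen--Struwe solutions as well as suitable ones.
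\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $n\ge2$ and let $\cN\subset\R^d$ be a smooth closed submanifold with second fundamental form $A$. The harmonic map flow of Eells and Sampson \cite{ES64} is
\begin{equation}\label{flow}
\pa_tu-\Delta u=A(u)(\na u,\na u).
\end{equation}
Smooth solutions can blow up in finite time \cite{CDY92}. Two classes of weak solutions have a partial regularity theory: the global solutions of Chen and Struwe \cite{CS89}, and the suitable solutions of \cite{Fel94,CLL95,Liu03}. Both obey two balance laws, which we state for measures in the spirit of \cite{AS97,LW02}.

\begin{defn}[Energy flow]
Fix $m\in(0,n]$. A nonnegative Radon measure $\mu$ on an open set $U\subset\R^n\times\R$ is an \emph{energy flow} if there is a Radon measure $Q=(Q_{\alpha\beta})_{0\le\alpha,\beta\le n}$, with values in the nonnegative symmetric matrices, such that $\zeta:=m\mu-\sum_{i=1}^nQ_{ii}\ge0$ and
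\begin{align}
\int\pa_t\theta\,\ud\mu&=\int\theta\,\ud Q_{00}+\int\pa_j\theta\,\ud Q_{0j},\label{E}\\
\int\operatorname{div}\xi\,\ud\mu&=\int\pa_i\xi^j\,\ud Q_{ij}+\int\xi^j\,\ud Q_{0j}\label{S}
\end{align}
for all $\theta\in C_0^\infty(U)$ and $\xi\in C_0^\infty(U,\R^n)$. Latin indices are summed from $1$ to $n$.
\end{defn}

The following are energy flows (see Lemma \ref{basic}). In (a) and (b), $m=2$.
\begin{itemize}
\item[(a)] A \emph{suitable solution}, as in \cite{FWWZ}, is a weak solution $u\in H^1(U,\cN)$ of \eqref{flow} for which \eqref{E} and \eqref{S} hold with $\mu_u=\frac12|\na u|^2\ud x\ud t$ and $Q_{\alpha\beta}=\pa_\alpha u\cdot\pa_\beta u\,\ud x\ud t$, where $\pa_0=\pa_t$.
\item[(b)] A \emph{Chen--Struwe solution} $u$ is a weak limit of smooth solutions $v_i$ of $\pa_tv-\Delta v+\kappa_i\na F(v)=0$. Here $\kappa_i\to\infty$ and $F$ is the truncated squared distance to $\cN$ from \cite{CS89}. We let $\mu_u$ be the weak$^*$ limit of $(\frac12|\na v_i|^2+\kappa_iF(v_i))\ud x\ud t$.
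\item[(c)] For an integral Brakke flow of codimension $m$, take $\mu=\mu_t\ud t$, $Q_{ij}=\pi^\perp_{ij}\mu$, $Q_{0j}=-H_j\mu$ and $Q_{00}\ge|H|^2\mu$, where $\pi^\perp$ is the normal projection.
\end{itemize}

Put $\|(x,t)\|=\max\{|x|,|t|^{1/2}\}$. Let $P_r(X)$ be the open balls and $\cP^k$ the Hausdorff measures of this metric. We write $\cF_\Lambda$ for the set of energy flows in $P_4=P_4(0)$ with $\mu(P_4)\le\Lambda$. Set
\[
\cP_{X_0,r}(x,t)=\Big(\frac{x-x_0}r,\frac{t-t_0}{r^2}\Big),\qquad T_{X_0,r}\mu=r^{m-n-2}(\cP_{X_0,r})_\#\mu .
\]
A \emph{tangent measure} at $X$ is a weak$^*$ limit of $T_{X,r_i}\mu$ with $r_i\to0$.

\subsection{Previous results of stratification theory}
A measure $\nu$ on $\R^n\times\R$ is (backward) \emph{self-similar at $X$} if the restriction of $T_{X,r}\nu$ to $\{t<0\}$ does not depend on $r$. We omit $X$ when $X=0$. Tangent measures are self-similar. Let $V(\nu)\subset\R^n$ be the space of directions in which $\nu$ is invariant on $\{t<0\}$, and let $\ud(\nu)=\dim V(\nu)$. We call $\nu$ \emph{static} if it is invariant under all time translations. Put $\rD(\nu)=\ud(\nu)+2$ if $\nu$ is static, and $\rD(\nu)=\ud(\nu)$ otherwise. The space-time and spatial strata are
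\begin{align*}
\Sg^k(\mu)&=\{X:\rD(\nu)\le k\text{ for every tangent measure $\nu$ at }X\},\\
\Sg^k(\mu,t)&=\{x:\ud(\nu)\le k\text{ for every tangent measure $\nu$ at }(x,t)\}.
\end{align*}

White's theorem \cite{Whi97} bounds the parabolic dimension of $\Sg^k$ by $k$, and the dimension of almost every time slice of it by $k-2$. Cheeger, Haslhofer and Naber \cite{CHN15} introduced quantitative strata, defined through tangent maps, and bounded the volume of their $r$-neighborhoods by $C_\gamma r^{n+2-k-\gamma}$ for all $\gamma>0$. For stationary harmonic maps, Naber and Valtorta \cite{NV17} removed the corresponding loss and proved that the strata are rectifiable. The closest work to this paper is that of Fu, Wang, Wu and Zhang \cite[Theorem 1.7]{FWWZ}. For suitable solutions they proved that $\Sg^k(\mu_u,t)$ is $k$-rectifiable for each fixed $t$, and they bounded the $(n-2)$-dimensional Minkowski content of each singular time slice. Their theorem does not relate different times.

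Space-time rectifiability is known for cylindrical singularities of mean curvature flow and Ricci flow \cite{CM16,FL26}, for nodal and singular sets of linear equations \cite{HKM25}, and for the support of a Brakke flow \cite{LWo26}. The parabolic notion of rectifiability used here is Mattila's \cite{Mat22}. Square function criteria for parabolic rectifiability appear in \cite{BGHH26} and in Koirala's announcement \cite{Koi26}, which leaves applications to geometric flows to later work. Our proofs do not use these criteria.

\subsection{Main results, difficulties and strategies}
A \emph{horizontal $k$-plane} is a set $V\times\{0\}$ with $\dim V=k$. A \emph{vertical $k$-plane} is a set $V\times\R$ with $\dim V=k-2$. For $\eta\in(0,1)$, a set $\Gamma$ is an \emph{$\eta$-graph} over such a plane $\Pi$ if $\dist(X-X',\Pi)\le\eta\|X-X'\|$ for all $X,X'\in\Gamma$. It is then the graph of an $\frac\eta{1-\eta}$-Lipschitz map on a subset of $\Pi$. A set is \emph{horizontally} (\emph{vertically}) \emph{$k$-rectifiable} if, for every $\eta$, countably many $\eta$-graphs over horizontal (vertical) $k$-planes cover $\cP^k$-almost all of it. Define
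\begin{align*}
\Sg^k_{\rm h}(\mu)&=\{X\in\Sg^k(\mu):\text{all tangent measures at $X$ have the same $V(\nu)$, of dimension }k\},\\
\Sg^k_{\rm v}(\mu)&=\{X\in\Sg^k(\mu):\text{all are static and have the same $V(\nu)$, of dimension }k-2\}.
\end{align*}

\begin{thm}\label{main}
Let $\mu$ be an energy flow, for instance $\mu=\mu_u$ for a suitable or Chen--Struwe solution with any target. Let $0\le k\le n$.
\begin{enumerate}
\item $\Sg^0(\mu)$ is countable. For $k\ge1$, $\Sg^k_{\rm h}(\mu)$ is horizontally $k$-rectifiable, $\Sg^k_{\rm v}(\mu)$ is vertically $k$-rectifiable, and
\[
\cP^k\big(\Sg^k(\mu)\setminus(\Sg^k_{\rm h}(\mu)\cup\Sg^k_{\rm v}(\mu))\big)=0 .
\]
In particular, $\Sg^k(\mu)$ is parabolically $k$-rectifiable in the sense of \cite{Mat22}.
\item $\Sg^k(\mu,t)$ is $k$-rectifiable for every $t$.
\item For $k\ge2$, almost every time slice of $\Sg^k(\mu)$ is $(k-2)$-rectifiable. The set of times at which $\Sg^1(\mu)$ has a nonempty slice is $\HH^{1/2}$-null.
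\end{enumerate}
\end{thm}

For suitable solutions, (2) is the rectifiability theorem of \cite{FWWZ}. We recover it by applying (1) to the flow stopped at time $t$.

For the quantitative results, fix a metric $\MM$ that induces weak$^*$ convergence of Radon measures on $P_1$. We say that $\mu$ is \emph{$(k,\va)$-symmetric at $(X,s)$} if $\MM(T_{X,s}\mu,\nu)<\va$ for some self-similar $\nu$ with $\rD(\nu)\ge k$. It is \emph{spatially $(k,\va)$-symmetric} there if one can take $\ud(\nu)\ge k$. For $\va\in(0,1)$ and $r\ge0$, with $s$ ranging over the positive numbers in $[r,\va]$, let
\begin{align*}
\Sg^k_{\va;r}&=\{X\in\overline P_1:\mu\text{ is not $(k+1,\va)$-symmetric at any }(X,s)\},\\
\hS^k_{\va;r}&=\{X\in\Sg^k_{\va;r}:\mu\text{ is not spatially $(k,\va)$-symmetric at any }(X,s)\}.
\end{align*}

\begin{thm}\label{volume}
There are $C,J$, depending only on $\va,\Lambda,n,m$, such that for $\mu\in\cF_\Lambda$ and $r\in(0,\frac12)$,
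\begin{align}
\cL^{n+1}(P_r(\Sg^k_{\va;r}))&\le Cr^{n+2-k}|\log r|^J&&(0\le k\le n),\label{vol1}\\
\cL^{n+1}(P_r(\hS^k_{\va;r}))&\le Cr^{n+2-k}&&(1\le k\le n).\label{vol2}
\end{align}
\end{thm}

No logarithm occurs in the elliptic case \cite{NV17} or on a time slice \cite[Theorem 9.1]{FWWZ}. In space-time it cannot be removed, although we do not determine the best exponent $J$.

\begin{thm}\label{example}
Let $k\ge0$ and $n\ge k+6$. There are a smooth closed target $\cN$, a suitable solution $u:P_4\to\cN$ and $\va,c>0$ such that $\cP^k(\Sg^k_{\va;0})=\infty$ and
\[
\cL^{n+1}(P_r(\Sg^k_{\va;0}))\ge c\,r^{n+2-k}|\log r|\quad\text{for all small }r.
\]
\end{thm}

The estimate \eqref{vol2} gives endpoint regularity. A \emph{harmonic $\ell$-sphere} is a nonconstant smooth harmonic map $\Ss^\ell\to\cN$. A \emph{quasi-harmonic $\ell$-sphere} is a nonconstant smooth critical point of $\int_{\R^\ell}|\na\psi|^2e^{-|y|^2/4}\ud y$ for which this integral is finite. Let $r_u(X)$ be the supremum of the $r\le1$ such that $u$ is smooth in $P_r(X)$ with $r|\na u|+r^2|\pa_tu|\le1$ there. On the singular set $\sing(u)$ we put $r_u=0$.

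\begin{thm}\label{regularity}
Let $2\le q\le n-1$. Suppose that $\cN$ has no harmonic $\ell$-spheres for $2\le\ell\le q$ and no quasi-harmonic $\ell$-spheres for $3\le\ell\le q$. Let $u$ be a suitable or Chen--Struwe solution with $\mu_u\in\cF_\Lambda$. Then, with $C=C(\Lambda,n,\cN)$,
\[
\cL^{n+1}\big(P_r(\{X\in P_1:r_u(X)<r\})\big)\le Cr^{q+2}\qquad(0<r<1).
\]
Hence $\|\na u\|_{L^{q+2,\infty}(P_1)}+\cP^{n-q}(\sing(u)\cap P_1)\le C$. Moreover, $\sing(u)\cap P_1$ is vertically $(n-q)$-rectifiable (for $q=n-1$ this means $\cP^1$-null).
\end{thm}

\begin{rem}
For $q=2$ the only hypothesis is the absence of harmonic $2$-spheres, and we get $\na u\in L^{4,\infty}(P_1)$. Under this hypothesis \cite{CHN15} gives $L^p$ for $p<4$, while \cite[Theorem 1.10]{FWWZ} is an $L^{3,\infty}$ bound on each time slice. For $q\ge3$, the range $p<q+2$ is obtained in \cite{CHN15} without excluding quasi-harmonic $q$-spheres.
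\end{rem}

\subsubsection{Challenges in space-time}
\emph{1. Points at different times.} Subtracting the self-similarity equations at two points controls only a combination of a spatial derivative and the time derivative. This is not enough near quasi-static points, where the flow is time independent in the past only.

\emph{2. Two kinds of planes.} A stratum may look horizontal at some scales and vertical at others.

\emph{3. No control of the future.} The monotonicity formula at a point says nothing about later times. The covering argument of \cite{NV17,NV18,EE19} therefore breaks down, and Theorem \ref{example} shows that its conclusion does too.

\subsubsection{Strategies}
For the first difficulty, we write almost self-similarity as a \emph{linear} equation for $\mu$ and take the commutator of two dilation fields. This isolates the spatial derivative with a square-summable error. The Euclidean Reifenberg theorems then suffice: we apply them to the spatial projection in the horizontal case and to time slices in the vertical case.

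For the second, we show that a change of type confines the stratum near a $(k-2)$-plane. For general measures this observation is also made in \cite{Koi26}.

For the third, we cover by cylinders that point forward in time, as for one-sided maximal functions \cite{FMO11}. This gives \eqref{vol2}. For \eqref{vol1} we use the decomposition by energy drops from \cite{CHN15}. In Theorem \ref{example} we choose the map first and the target metric afterwards, a device used for stationary harmonic maps in \cite{JLY26}.

Sections \ref{prelim} and \ref{quant} contain the preliminary material. The covering lemmas are stated in Section \ref{cover} and proved in Section \ref{coverproof}, using Sections \ref{reif}--\ref{dich}. Section \ref{proofs} proves Theorems \ref{main}, \ref{volume} and \ref{regularity}, and Section \ref{ex} proves Theorem \ref{example}.

\subsection{Notations and conventions}
\begin{itemize}
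\item We write $X=(x,t)$, $X'=(x',t')$, $X_i=(x_i,t_i)$ and $Y=(y,t_Y)$.
\item Distances and diameters in space-time refer to $\|\cdot\|$, and $P_r(S)$ is the $r$-neighborhood of $S$.
\item A constant written $C(n)$ depends only on $n$. Other constants may depend on $n,m,\Lambda$ and, from Section \ref{quant} on, on $\va$. We pass to subsequences without relabeling.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Localized energy inequality}
\begin{lem}\label{basic}
\begin{enumerate}
\item If \eqref{E} holds only with ``$\ge$'' for $\theta\ge0$, then $\mu$ is still an energy flow. In particular, $\mu\llcorner\{t<t_0\}$ is an energy flow whenever $\mu$ is.
\item Weak$^*$ limits of energy flows are energy flows.
\item If $\mu\in\cF_\Lambda$ and $I\subset(-15,16)$ is an interval, then $\mu(B_{7/2}\times I)\le C|I|$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the difference of the two sides of \eqref{E} is a nonnegative measure, which we add to $Q_{00}$. For the truncation, multiply the test functions by nonincreasing functions $h(t)\uparrow1_{\{t<t_0\}}$.

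Now test \eqref{E} with $h(t)\theta^2(x)$, where $h\ge0$. Since $Q\ge0$ and $\zeta\ge0$, Cauchy's inequality gives
\[
\tfrac12\int h\theta^2\,\ud Q_{00}\le\int(h'\theta^2+2mh|\na\theta|^2)\,\ud\mu .
\]
So $Q$ is locally bounded in terms of $\mu$, and (2) follows. For (3), let $h$ rise from $0$ to $1$ in $(-16,-15)$ and fall linearly to $0$ across $I$.
\end{proof}

\subsection{Monotonicity formula}
Fix $X_0$. On $\{t<t_0\}$ put $\tau=t_0-t$ and
\[
b=-\frac{x-x_0}{2\tau},\quad Z=(1,b),\quad G_{X_0}=\tau^{\frac{m-n}2}e^{-\frac{|x-x_0|^2}{4\tau}},\quad\omega_{X_0}=Q(Z,Z)+\frac\zeta{2\tau}\ge0 .
\]
Adding \eqref{E} to \eqref{S} with $\xi=\theta b$, we get
\begin{equation}\label{identity}
\int\Big(\pa_t\theta+b\cdot\na\theta-\frac{n-m}{2\tau}\theta\Big)\ud\mu=\int\theta\,\ud\omega_{X_0}+\int\ud Q\big(Z,(0,\na\theta-\theta b)\big).
\end{equation}
Fix $\varphi\in C_0^\infty(B_{7/2},[0,1])$ with $\varphi=1$ on $B_3$. Fix $0\le\gamma\in C_0^\infty((1,4))$ with $\int\gamma=1$ and $\gamma>0$ on $[\frac32,\frac72]$. We use the following versions of Struwe's density \cite{Str88}:
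\[
\Phi_\mu(X_0,r)=\frac1{r^2}\int\varphi^2G_{X_0}\gamma\Big(\frac\tau{r^2}\Big)\ud\mu+C_1r^2,\qquad
\Phi^0_\nu(X_0,r)=\frac1{r^2}\int G_{X_0}\gamma\Big(\frac\tau{r^2}\Big)\ud\nu .
\]

\begin{prop}\label{mono}
There are $C_0,C_1$ such that for $\mu\in\cF_\Lambda$, $X_0\in P_2$ and $0<r<R\le1$,
\begin{equation}\label{monoeq}
\Phi(X_0,R)-\Phi(X_0,r)\ge\frac12\int_{\{|x|<3,\ 4r^2\le\tau\le R^2\}}G_{X_0}\,\ud\omega_{X_0}.
\end{equation}
Moreover $0\le\Phi\le C_0$, and for $Y\in P_{3/2}$ and $r\le\frac12$,
\begin{equation}\label{growth}
\mu(P_r(Y))\le C_0r^{n+2-m}.
\end{equation}
\end{prop}
\begin{proof}
Let $G=G_{X_0}$ and $h(t)=\int_{\tau/R^2}^{\tau/r^2}\gamma$. Then $h=1$ for $4r^2\le\tau\le R^2$, and $\int h\,\ud t\le4(R^2-r^2)$. Take $\theta=h\varphi^2G$ in \eqref{identity}. Since $\na G=Gb$ and $\pa_tG=(\frac{n-m}{2\tau}-|b|^2)G$, Cauchy's inequality gives
\[
\int h'\varphi^2G\,\ud\mu\ge\frac12\int h\varphi^2G\,\ud\omega_{X_0}-\int hG\big(2m|\na\varphi|^2+b\cdot\na\varphi^2\big)\ud\mu .
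\]
The function $G(1+|b|)$ is bounded on $\supp\na\varphi$. By Lemma \ref{basic}(3), the last integral is at most $C_1(R^2-r^2)$. This proves \eqref{monoeq}, and so $\Phi(X_0,r)\le\Phi(X_0,1)\le C$. Taking $X_0=(y,t_Y+\frac52r^2)$ gives \eqref{growth}.
\end{proof}

We put $\Phi(X,0)=\lim_{r\to0}\Phi(X,r)$. Consider the operators
\[
L_Y=(x-y)\cdot\na+2(t-t_Y)\pa_t+(n+2-m).
\]
Differentiating $T_{Y,r}\nu$ in $r$ shows that $\nu$ is self-similar at $Y$ exactly when $\int L_Y\phi\,\ud\nu=0$ for all $\phi\in C_0^\infty(\{t<t_Y\})$. The next lemma is a quantitative form of this.

\begin{lem}\label{linear}
Let $\mu\in\cF_\Lambda$, $X\in\overline P_1$, $a\ge2$ and $s\le\frac1{4a}$. If $\phi$ is smooth and supported in $D_a=\overline B_a\times[-a^2,-4a^{-2}]$, then
\[
\Big(\int L_0\phi\,\ud T_{X,s}\mu\Big)^2\le C_a\|\phi\|_{C^1}^2\big(\Phi(X,as)-\Phi(X,s/a)\big).
\]
\end{lem}
\begin{proof}
Let $W\le C_0$ be the difference of densities, and let $\omega_0$ be the measure associated with the rescaled flow $T_{X,s}\mu$. The integral in \eqref{monoeq} is scale invariant, so $\omega_0(D_a)\le C_aW$. Also $T_{X,s}\mu(D_a)\le C_a$. With $\theta=2t\phi$, the left side of \eqref{identity} for the rescaled flow is $\int L_0\phi\,\ud T_{X,s}\mu$. By Cauchy's inequality, the right side is at most $C_a\|\phi\|_{C^1}(W+\sqrt W)$ in absolute value.
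\end{proof}

\subsection{Compactness and blow-ups}
Call an energy flow on $\R^n\times\R$ \emph{entire} if it satisfies \eqref{growth} for all $Y$ and $r$.

\begin{prop}\label{blow}
Let $\mu_i\in\cF_\Lambda$, $X_i\in\overline P_1$ and $s_i\to0$. A subsequence of $T_{X_i,s_i}\mu_i$ converges to an entire flow $\nu$. Suppose that $X_i'\in\overline P_1$ and $\cP_{X_i,s_i}(X_i')\to Y$. Then:
\begin{enumerate}
\item $\Phi_{\mu_i}(X_i',\rho s_i)\to\Phi^0_\nu(Y,\rho)$ for every $\rho>0$.
\item If $\Phi_{\mu_i}(X_i',as_i)-\Phi_{\mu_i}(X_i',s_i/a)\to0$ for every $a\geq2$, then $\nu$ is self-similar at $Y$. In particular, tangent measures are self-similar.
\end{enumerate}
Moreover, for any entire flow $\nu$ the function $\Phi^0_\nu(Y,\cdot)$ is nondecreasing, and $\omega_Y=0$ if $\nu$ is self-similar at $Y$.
\end{prop}
\begin{proof}
Convergence follows from \eqref{growth} and Lemma \ref{basic}(2). In (1), the Gaussian tails are uniformly small by \eqref{growth} and the bound $\mu_i(P_4)\le\Lambda$. Lemma \ref{linear} gives (2). For the last claim, repeat the proof of \eqref{monoeq} with $\varphi(x/L)$ and let $L\to\infty$.
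\end{proof}

\begin{rem}\label{inherit}
Suppose that a self-similar entire flow $\nu$ is the limit of $\mu_{u_i}$, and that $u_i\rightharpoonup w$ in $H^1_{\rm loc}$. By lower semicontinuity, the limit $Q$ dominates $(\pa_\alpha w\cdot\pa_\beta w)$. Hence $(x-y)\cdot\na w+2(t-t_Y)\pa_tw=0$ on $\{t<t_Y\}$ whenever $\nu$ is self-similar at $Y$. Subtracting such equations shows that $w$ has all the symmetries counted by $\rD(\nu)$. In particular, the strata defined through tangent maps are contained in ours.
\end{rem}

We have $L_0-L_Y=y\cdot\na+2t_Y\pa_t$ and $[L_0,L_Y]=y\cdot\na+4t_Y\pa_t$. Therefore
\begin{equation}\label{comm}
y\cdot\na=L_0(2-L_Y)-L_Y(2-L_0),\qquad 2t_Y\pa_t=L_0(L_Y-1)-L_Y(L_0-1).
\end{equation}

\begin{lem}[Cone splitting]\label{cone}
Let $\nu$ be an entire flow that is self-similar at $Y^*=(y^*,t^*)$, and let $t_Y\le t^*$.
\begin{enumerate}
\item Suppose that $\nu$ is also self-similar at $Y$. Then, on $\{t<t^*\}$, $\nu$ is invariant in the direction $y-y^*$, and it is time independent if $t_Y<t^*$.
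\item If $t_Y<t^*$, every tangent measure of $\nu$ at $Y$ is static and invariant under $V(T_{Y^*,1}\nu)$. If $\nu$ is time independent on $\{t<t^*\}$, these tangent measures are also invariant in the direction $y-y^*$.
\end{enumerate}
\end{lem}
\begin{proof}
Translate so that $Y=0$. In (1), \eqref{comm} gives the invariances on $\{t<0\}$, and dilations about $Y^*$ extend them to $\{t<t^*\}$.

In (2), $T_{0,r}\nu$ is self-similar at $Y_r=(y^*/r,t^*/r^2)$, and $r^2L_{Y_r}\to-2t^*\pa_t$ as $r\to0$. So tangent measures are static, and they clearly keep the spatial invariances of $\nu$. In the time independent case, self-similarity reads $\int((x-y^*/r)\cdot\na\phi+(n-m)\phi)\,\ud T_{0,r}\nu=0$. Multiply this by $r$ and let $r\to0$.
\end{proof}

\section{Quantitative space-time stratification}\label{quant}

\begin{lem}\label{union}
Suppose that an entire flow $\nu$ is an $\MM$-limit of self-similar measures with $\rD\ge j$ (or with $\ud\ge j$). Then its tangent measures at $0$ have $\rD\ge j$ (respectively $\ud\ge j$). Consequently, $\Sg^k(\mu)\cap\overline P_1=\bigcup_{\va}\Sg^k_{\va;0}$ for $\mu\in\cF_\Lambda$.
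\end{lem}
\begin{proof}
Along a subsequence, the spatial invariances pass to $\nu$ on $P_1\cap\{t<0\}$, and time independence passes to $\nu$ on $P_1$. Blowing up makes them global. If $X$ lies in no $\Sg^k_{\va;0}$, this applies with $j=k+1$ to some tangent measure $\nu$ at $X$. Tangent measures of $\nu$ at $0$ are tangent measures of $\mu$ at $X$, so $X\notin\Sg^k(\mu)$. The reverse inclusion is immediate.
\end{proof}

We measure spatial symmetry by a quadratic form. Fix a sequence $\{\phi_l\}$ that is dense in $C_0^\infty(\{t<-26\})$, and put
\[
A^N_\nu(v)=\sum_{l\le N}\Big(\int v\cdot\na\phi_l\,\ud\nu\Big)^2,\qquad v\in\R^n .
\]
Let $\lda_1(\nu)\le\dots\le\lda_n(\nu)$ be its eigenvalues. Set $\lda_j=0$ for $j\le0$ and $\lda_{n+1}=\infty$. Let $\cK$ be the weak$^*$ compact set of self-similar measures that satisfy \eqref{growth} for all $Y$ and $r$. For $\nu\in\cK$, self-similarity gives $V(\nu)=\bigcap_N\ker A_\nu^N$.

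\begin{lem}\label{eigen}
Given $\va$, there is $N$ such that the following holds with $\sigma=1/N$. If $\nu\in\cK$ and $\lda_j(\nu)\le\sigma$, then $\MM(\nu,\nu')<\va/2$ for some $\nu'\in\cK$ with $\ud(\nu')\ge j$. If $\nu$ is static, $\nu'$ can be chosen static.
\end{lem}
\begin{proof}
Otherwise there are counterexamples $\nu_N$, $N\to\infty$, with a common $j\in[1,n]$. We may assume that all or none of them are static, that $\nu_N\to\nu'$, and that the spans of their first $j$ eigenvectors converge to some $V$. Then $A^N_{\nu'}$ vanishes on $V$ for every $N$. So $\nu'$ has the required properties for large $N$, a contradiction.
\end{proof}

From now on $\va$, $N$ and $\sigma$ are fixed, and $\mu\in\cF_\Lambda$. Fix $a\ge2$ such that $\phi_l(\cdot+Y)$ is supported in $D_a$ whenever $l\le N$ and $\|Y\|\le5$. For $X\in\overline P_1$ and $0<s\le\frac1{4a}$, define the continuous functions
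\[
\lda_j(X,s)=\lda_j(T_{X,s}\mu),\qquad W(X,s)=\Phi(X,as)-\Phi(X,s/a).
\]

\begin{defn}
Let $0<\delta\le\min\{\va,\frac1{4a}\}$ and $0\le r\le R\le\delta$. A point $X\in\overline P_1$ is \emph{$\delta$-pinched} on $[r,R]$ if $\Phi(X,R/\delta)-\Phi(X,\delta r)\le\delta$. Such a point is called
\begin{itemize}
\item \emph{$k$-admissible} on $[r,R]$ if moreover $X\in\Sg^k_{\va;\delta r}$;
\item \emph{$j$-rigid} on $[r,R]$ if moreover $\lda_{j+1}(X,s)\ge\sigma$ for all positive $s\in[r,R]$.
\end{itemize}
\end{defn}

These conditions are closed in $X$ and pass to subintervals. By monotonicity, a $\delta$-pinched point satisfies
\begin{equation}\label{dini}
W(X,s)\le\delta\ \text{ for }s\in[r,R],\qquad\int_r^RW(X,s)\frac{\ud s}s\le2\delta\log a .
\end{equation}
The next lemma adapts the treatment of quasi-static points in \cite{Whi97,CHN15}.

\begin{lem}\label{thin}
Given $\rho\in(0,\frac12]$, the following holds for all small $\delta$. Let $X,X'$ be $k$-admissible on $[s,s]$, with $\|X-X'\|\le5s$. Then $\lda_{k+1}(X,s)\ge\sigma$. If $\lda_{k-1}(X,s)\le\sigma$, then $|t-t'|\le\rho^2s^2$.
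\end{lem}
\begin{proof}
Take counterexamples with $\delta_i\to0$. By Proposition \ref{blow}, $T_{X_i,s_i}\mu_i\to\nu\in\cK$, and $\nu$ is also self-similar at $Y=\lim\cP_{X_i,s_i}(X_i')$. If $\lda_{k+1}(\nu)\le\sigma$, Lemma \ref{eigen} shows that $\mu_i$ is $(k+1,\va)$-symmetric at $(X_i,s_i)$ for large $i$, which is excluded.

So the second claim fails, and we have $\lda_{k-1}(\nu)\le\sigma$ and $|t_Y|\ge\rho^2$. Let $Y_-$ be the earlier of the points $0$ and $Y$. By Lemma \ref{cone}(1), $T_{Y_-,\rho}\nu$ is time independent on $\{t<1\}$ and equals $\nu$ on $\{t<0\}$. Hence it agrees on $P_1$ with a static element of $\cK$ that has the same eigenvalues as $\nu$. By Lemma \ref{eigen}, $\mu_i$ is $(k+1,\va)$-symmetric at $(X_i,\rho s_i)$ or at $(X_i',\rho s_i)$ for large $i$. This is again excluded.
\end{proof}

\section{Main covering lemmas}\label{cover}
The main theorems rest on two covering results, whose proofs are given in Section \ref{coverproof}.

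\begin{lem}\label{cover1}
Let $0\le k\le n$ and let $\delta$ be small, depending only on $\va,\Lambda,n,m$. Let $S$ be a set of diameter at most $R$ whose points are $k$-admissible on $[r,R]$.
\begin{enumerate}
\item If $r>0$, every $r$-separated subset of $S$ has at most $C(n)(R/r)^k$ points.
\item If $r=0$, let $S^*$ be the set of $X\in S$ such that $\lda_{k-1}(X,s)=\sigma$ for arbitrarily small $s$. Then $\cP^k(S^*)=0$.
\end{enumerate}
\end{lem}

\begin{lem}\label{cover2}
For $1\le k\le n$ and $r\in(0,1)$, every $r$-separated subset of $\hS^k_{\va;r}$ has at most $Cr^{-k}$ points.
\end{lem}

\section{Reifenberg-type theorems}\label{reif}
We need two Euclidean results. For a finite measure $\fm$ on $\R^n$ and $1\le j\le n-1$, let
\[
D^j_\fm(x,s)=\inf_Ls^{-j-2}\int_{B_s(x)}\dist^2(y,L)\,\ud\fm(y),
\]
where $L$ ranges over the affine $j$-planes.

\begin{thm}[{\cite[Theorem 3.4]{NV17}}]\label{NV}
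There are $\delta_{\rm R},C_{\rm R}>0$, depending only on $n$, with the following property. Let $B_{r_i}(x_i)$ be disjoint balls with $x_i\in B_{s_0}(x_0)$ and $r_i\le s_0$, and let $\fm=\sum r_i^j\delta_{x_i}$. If
\[
\int_{B_\rho(x)}\int_0^\rho D_\fm^j(y,s)\frac{\ud s}s\,\ud\fm(y)<\delta_{\rm R}\rho^j
\]
for every ball $B_\rho(x)$, then $\sum r_i^j\le C_{\rm R}s_0^j$.
\end{thm}

\begin{thm}[{\cite[Corollary 1.3]{AT15}}]\label{AT}
Let $E\subset\R^n$ be a Borel set with $\HH^j(E)<\infty$. If $\int_0^1D^j_{\HH^j\llcorner E}(x,s)\frac{\ud s}s<\infty$ for $\HH^j$-a.e.\ $x\in E$, then $E$ is $j$-rectifiable.
\end{thm}

\section{\texorpdfstring{$L^2$}{L2}-best approximation estimates}

\subsection{An estimate for two points at different times}
Let $V_j(X,s)$ be the span of $j$ orthonormal eigenvectors of $A^N_{T_{X,s}\mu}$ with the smallest eigenvalues.

\begin{prop}\label{twopoint}
Let $X,X'\in\overline P_1$, $s\le\frac1{4a}$ and $\|X-X'\|\le5s$. If $\lda_{j+1}(X,s)\ge\sigma$, then
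\begin{equation}\label{two}
\dist^2\big(x'-x,V_j(X,s)\big)\le Cs^2\big(W(X,s)+W(X',s)\big).
\end{equation}
\end{prop}
\begin{proof}
Let $Y=\cP_{X,s}(X')$ and $l\le N$. Put $\psi=(2-L_Y)\phi_l$ and $\psi'=((2-L_0)\phi_l)(\cdot+Y)$. Both are supported in $D_a$ and bounded in $C^1$. By \eqref{comm},
\[
\int y\cdot\na\phi_l\,\ud T_{X,s}\mu=\int L_0\psi\,\ud T_{X,s}\mu-\int L_0\psi'\,\ud T_{X',s}\mu .
\]
Lemma \ref{linear} now gives $A^N_{T_{X,s}\mu}(y)\le C(W(X,s)+W(X',s))$. The left side is at least $\sigma\dist^2(y,V_j(X,s))$.
\end{proof}

\subsection{Packing estimates}
Call a set \emph{spacelike} if $|t-t'|\le|x-x'|^2$ for any two of its points. The projection to $\R^n$ is an isometry on such a set.

\begin{lem}\label{pack}
Let $0\le j\le n$ and let $\delta$ be small. Let $\{X_i\}$ be a spacelike set of diameter at most $R$, where $X_i$ is $j$-rigid on $[r_i,R]$ and $r_i>0$. If the balls $B_{r_i}(x_i)$ are disjoint, then $\sum r_i^j\le C(n)R^j$.
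\end{lem}
\begin{proof}
We may assume that the family is finite. For $j=n$, compare volumes. For $j=0$, \eqref{two} with $s=|x_i-x_l|$ gives $s^2\le C\delta s^2$, so there is at most one point.

Let $1\le j\le n-1$. We prove by induction on the number of points that
\begin{equation}\label{ind}
\sum\{r_i^j:x_i\in B_s(x),\ r_i\le s\}\le C_{\rm R}s^j\qquad\text{for all }x\text{ and }s.
\end{equation}
Removing one point and using the induction hypothesis, we get \eqref{ind} with $C_{\rm R}+1$ in place of $C_{\rm R}$.

Put $\fm=\sum r_i^j\delta_{x_i}$. Let $w_i(s)=W(X_i,s)$ for $r_i\le s\le R$, and $w_i(s)=(R/s)^2W(X_i,R)$ for $s>R$. By \eqref{dini}, $\int_{r_i}^\infty w_i\frac{\ud s}s\le C\delta$. If $0<|x_i-x_l|<s$, then $r_i,r_l<s$. So \eqref{two}, used at the scale $\min\{s,R\}$, gives
\[
D_\fm^j(x_i,s)\le Cs^{-j}\sum_{l:\,0<|x_l-x_i|<s}r_l^j\,(w_i(s)+w_l(s)).
\]
Sum over $x_i\in B_\rho(x)$, use the symmetry in $i$ and $l$, and apply the weaker form of \eqref{ind} twice. We obtain
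\[
\int_{B_\rho(x)}\int_0^\rho D^j_\fm\frac{\ud s}s\,\ud\fm\le C\sum_{x_i\in B_{2\rho}(x),\ r_i\le\rho}r_i^j\int_{r_i}^\infty w_i\frac{\ud s}s\le C\delta\rho^j .
\]
The same bound holds for every subfamily. If $C\delta<\delta_{\rm R}$, Theorem \ref{NV} gives \eqref{ind}.
\end{proof}

\begin{cor}\label{vpack}
Let $2\le k\le n$ and let $\delta$ be small. Let $\{X_i\}$ have diameter at most $R$, where $X_i$ is $(k-2)$-rigid on $[r_i,R]$ and $r_i>0$. Put $I_i=(t_i+\frac12r_i^2,t_i+r_i^2)$. If the sets $B_{r_i}(x_i)\times I_i$ are disjoint, then $\sum r_i^k\le C(n)R^k$.
\end{cor}
\begin{proof}
Fix $t$. The points with $t\in I_i$ have disjoint balls $B_{r_i}(x_i)$ and form a spacelike set. By Lemma \ref{pack}, $\sum r_i^{k-2}1_{I_i}(t)\le C(n)R^{k-2}$. Integrate in $t$, noting that all the $I_i$ lie in an interval of length $2R^2$.
\end{proof}

\section{A one-sided dichotomy property}\label{dich}
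Let $P_s^+(X)=B_{2s}(x)\times[t,t+s^2)$. The following result replaces the dichotomy of \cite{NV18,EE19,FWWZ}. It concerns only the future of $X$.

\begin{prop}\label{dichotomy}
Let $1\le k\le n$ and $\delta,\rho\in(0,1)$. There is $\eta\in(0,\min\{\delta,\rho\})$, depending only on $\delta,\rho,\va,\Lambda,n,m$, with the following property. Let $s\le\eta$, $E\in\R$ and $X\in\hS^k_{\va;\eta s}$. Suppose that
\begin{equation}\label{stop}
\Phi(X,\delta s/2)\le E-\delta\qquad\text{or}\qquad\min_{s'\in[s/2,s]}\lda_{k-1}(X,s')\le\sigma .
\end{equation}
Then $C(n)\rho^{1-k}$ sets of diameter at most $\rho s$ cover
\[
F=\{X'\in\hS^k_{\va;\eta s}\cap P_s^+(X):E-\eta\le\Phi(X',\eta s)\le\Phi(X',s/\eta)\le E\}.
\]
\end{prop}
\begin{proof}
Take counterexamples with $\eta_i\to0$. We may assume that $T_{X_i,s_i}\mu_i\to\nu$ and $E_i\to E$, and that the rescaled sets $F_i$ converge in Hausdorff distance to a nonempty compact set $F_\infty\subset\overline B_2\times[0,1]$. By Proposition \ref{blow}, $\nu$ is self-similar at every $Y\in F_\infty$, with $\Phi^0_\nu(Y,\cdot)\equiv E$.

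Let $Y^*=(y^*,t^*)\in F_\infty$ have the largest time, and put $V=V(T_{Y^*,1}\nu)$. The definition of $\hS^k$ gives $\dim V\le k-1$. Lemma \ref{cone}(1) gives $F_\infty\subset(y^*+V)\times[0,1]$. If $F_\infty$ lies in one time slice, or if $\dim V\le k-3$, then $C(n)\rho^{1-k}$ open balls of radius $\rho/2$ cover $F_\infty$. They also cover the rescaled $F_i$ for large $i$, a contradiction.

Hence $\dim V\ge k-2$, $t^*>0$, and $\nu$ is time independent on $\{t<t^*\}$. Suppose that $y^*\notin V$. By Lemma \ref{cone}(2), the tangent measures of $\nu$ at $0$ have $\rD\ge k+1$. So for some fixed small $\kappa$, $\mu_i$ is $(k+1,\va)$-symmetric at $(X_i,\kappa s_i)$ for large $i$. This is excluded.

Therefore $y^*\in V$, and $\nu=T_{Y^*,1}\nu$ on $\{t<0\}$. Thus $\nu$ is self-similar and $\Phi^0_\nu(0,\cdot)\equiv E$. The first alternative in \eqref{stop} then fails for large $i$, and the second gives $\lda_{k-1}(\nu)\le\sigma$. On $P_1$, the measure $T_{0,\sqrt{t^*}}\nu$ agrees with a static element of $\cK$ that has the same eigenvalues as $\nu$. By Lemma \ref{eigen}, $\mu_i$ is $(k+1,\va)$-symmetric at $(X_i,\sqrt{t^*}s_i)$ for large $i$, a contradiction.
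\end{proof}

\section{The proof of the covering lemmas}\label{coverproof}

\subsection{Proof of Lemma \ref{cover1}}
If $r=0$, replace $S$ by $S^*$, which is empty for $k\le1$. For $X\in S$, let $r_X$ be the largest $s\in[r,R]$ with $\lda_{k-1}(X,s)=\sigma$. Put $r_X=r$ if there is no such $s$. Then $r_X>0$. Vitali's argument gives points $X_i\in S$, with $r_i=r_{X_i}$, such that $\|X_i-X_l\|\ge r_i+r_l$ for $i\ne l$ and $S\subset\bigcup P_{5r_i}(X_i)$.

On $[r_i,R]$, the function $\lda_{k-1}(X_i,\cdot)$ is either everywhere at least $\sigma$ or everywhere at most $\sigma$. Points of the first kind are $(k-2)$-rigid, so Corollary \ref{vpack} applies to them. Points of the second kind are $k$-rigid by Lemma \ref{thin}. The same lemma with $s=\|X_i-X_l\|$ shows that they form a spacelike set, so Lemma \ref{pack} applies to them. Together,
\[
\sum r_i^k\le C_2(n)R^k .
\]

Suppose that $r_i>r$. Then $\lda_{k-1}(X_i,r_i)=\sigma$, so Lemma \ref{thin} and Proposition \ref{twopoint} both apply. Given $\rho$, if $\delta$ is small, every $X\in S\cap P_{5r_i}(X_i)$ satisfies
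\[
|t-t_i|\le\rho^2r_i^2,\qquad\dist\big(x-x_i,V_{k-2}(X_i,r_i)\big)\le\rho r_i .
\]
Hence $C_3(n)\rho^{2-k}$ sets of diameter at most $\rho r_i$ cover $S\cap P_{5r_i}(X_i)$. Fix $\rho=\rho(n)\le\frac12$ with $C_2C_3\rho^2\le\frac12$, and then fix $\delta$.

If $r=0$, we have covered $S$ by subsets of diameters at most $R_l\le R/2$, where $\sum R_l^k\le\frac12R^k$. Iterating this proves (2).

If $r>0$, let $M<\infty$ be the supremum of $(r/R')^k\#S'$ over $R'\in[r,R]$ and $r$-separated sets $S'\subset S$ of diameter at most $R'$. Apply the construction to $S'$ and $R'$. A ball with $\rho r_i<r$ contains at most $C(n)$ points of $S'$. Any other ball contains at most $C_3\rho^2M(r_i/r)^k$ points. Thus $M\le C(n)+M/2$, which proves (1).\qed

\subsection{Proof of Lemma \ref{cover2}}
Fix $\delta$ as in Corollary \ref{vpack}. Let $\rho=\rho(n)$ be chosen below, and take $\eta$ from Proposition \ref{dichotomy}. We may assume $r\le\eta$. Let $M(E)$ be the supremum of $(r/R)^k\#S$ over $R\in[r,\eta]$ and $r$-separated sets $S\subset\hS^k_{\va;r}$ of diameter at most $R$ on which $\Phi(\cdot,R/\eta)\le E$. It is finite, and it vanishes for $E<0$.

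Fix such $R$ and $S$. For $X\in S$, let $s_X$ be the largest $s\in\{R,R/2,R/4,\dots\}$ such that $s\le2r/\eta^2$ or \eqref{stop} holds. Then $s_X\ge r$. If $s_X<R$, then \eqref{stop} fails at $2s_X,\dots,R$. In that case $k\ge2$ and $X$ is $(k-2)$-rigid on $[s_X,R]$.

Order $S$ by decreasing $s_X$, and break ties by increasing time. Going through this list, select each point that does not lie in $P^+_{s_i}(X_i)$ for a previously selected $X_i$, where $s_i=s_{X_i}$. The selected cylinders cover $S$.

We claim that the sets $B_{s_i}(x_i)\times(t_i+\frac12s_i^2,t_i+s_i^2)$ are disjoint. Suppose that the sets with indices $i<l$ meet. Then $|x_l-x_i|<2s_i$ and $t_l<t_i+s_i^2$. If $s_l=s_i$, the ordering gives $t_l\ge t_i$. If $s_l\le s_i/2$, then $t_l>t_i+\frac12s_i^2-s_l^2>t_i$. In both cases $X_l\in P^+_{s_i}(X_i)$, a contradiction. By volume, at most $C(n)$ indices have $s_i=R$. Corollary \ref{vpack} applies to the others, so $\sum s_i^k\le C(n)R^k$.

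If $s_i\le2r/\eta^2$, then $P^+_{s_i}(X_i)$ contains at most $C$ points of $S$. Otherwise Proposition \ref{dichotomy} applies. The points of $S$ in the set $F$ then number at most $C(n)\rho M(E)(s_i/r)^k$. The remaining points of $S$ in the cylinder satisfy $\Phi(\cdot,\eta s_i)<E-\eta$. Splitting them into $C$ sets of diameter at most $\eta^2s_i$, we see that they number at most $CM(E-\eta)(s_i/r)^k$. Summing over $i$ gives
\[
M(E)\le C(n)\rho M(E)+C\big(1+M(E-\eta)\big).
\]
Choose $\rho$ with $C(n)\rho\le\frac12$. After at most $C_0/\eta+1$ iterations we get $M(C_0)\le C$. It remains to cover $\overline P_1$ by sets of diameter $\eta$.\qed

\section{Proof of main theorems}\label{proofs}
In this section $\delta$ is fixed so that Lemmas \ref{cover1} and \ref{pack} hold, and Lemma \ref{thin} holds with $\rho=\frac12$.

\subsection{Proof of Theorem \ref{volume}}
Lemma \ref{cover2} gives \eqref{vol2}. For \eqref{vol1}, let $2^{-I-1}<r\le2^{-I}$ and $J=\lfloor C_0/\delta\rfloor+1$. Sort the points $X\in\Sg^k_{\va;r}$ into classes according to the nonincreasing function $i\mapsto\lfloor\Phi(X,2^{-i})/\delta\rfloor$, $0\le i\le I$. There are at most $(I+2)^J$ classes, and each function has at most $J$ maximal intervals of constancy.

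Let $[p,p']$ be such an interval. We claim that a subset of the class with diameter at most $2^{-p}$ is covered by $C2^{k(p'+1-p)}$ sets of diameter at most $2^{-p'-1}$. This is trivial if $2^{-p'}/\delta>\delta2^{-p}$. Otherwise the points of the class are $k$-admissible on $[2^{-p'}/\delta,\delta2^{-p}]$, and the claim follows from Lemma \ref{cover1}(1). Multiplying over the intervals, we cover each class by $C^{J+1}r^{-k}$ sets of diameter at most $r$.\qed

\subsection{Proof of Theorem \ref{main}}
\emph{Step 1. Reduction.} By scaling and Lemma \ref{union}, it suffices for (1) to consider $\Sg^k_{\va;0}$ with $\mu\in\cF_\Lambda$. This set is a countable union of compact sets $S$ as in Lemma \ref{cover1} with $r=0$. By part (1) of that lemma, $\cP^k(S)<\infty$. This settles $k=0$, so let $k\ge1$.

Discard the null sets $S^*$. At every other point, $\lda_{k-1}(X,s)-\sigma$ has a fixed sign for small $s$. By Egorov's theorem and Lemma \ref{thin}, almost all of $S$ is covered by countably many compact sets $K$ of the following kind. The convergence $\Phi(\cdot,s)\to\Phi(\cdot,0)$ is uniform on $K$, the diameter of $K$ is at most some $R$, and one of two cases holds:
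\begin{itemize}
\item[(H)] $\lda_{k-1}\le\sigma$ on $K\times(0,R]$, $K$ is spacelike, and its points are $j$-rigid on $[0,R]$ with $j=k$;
\item[(V)] $k\ge2$, and the points of $K$ are $j$-rigid on $[0,R]$ with $j=k-2$.
\end{itemize}
Suppose that $X,X_i\in K$, $s_i\to0$, $T_{X,s_i}\mu\to\nu$ and $\cP_{X,s_i}(X_i)\to Y$. Rigidity gives $\ud(\nu)\le j$. Uniform convergence, Proposition \ref{blow} and Lemma \ref{cone} give
\begin{equation}\label{star}
\nu\text{ is self-similar at }Y,\qquad y\in V(\nu).
\end{equation}
In case (H) we also have $t_Y=0$, because at small scales Lemma \ref{thin} applies on $K$ with every $\rho$.

Let $G$ be the set of $X\in K$ at which $V(\nu)$ is the same $j$-dimensional space $V_X$ for all tangent measures $\nu$. This set is Borel. Indeed, by compactness of the Grassmannian, $X\in G$ exactly when
\[
\lim_{s\to0}\ \min_{\dim V=j}\ \sup_{0<s'\le s}\operatorname{tr}\big(A^{N'}_{T_{X,s'}\mu}|_V\big)=0\quad\text{for every }N'.
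\]

\emph{Step 2. If $K'\subset K$ is compact and spacelike, then $\cP^j(K'\setminus G)=0$.} If $j=0$ then $G=K$, so let $j\ge1$. Let $E\subset\R^n$ be the projection of $K'$, and put $\fm=\HH^j\llcorner E$. Lemma \ref{pack} with equal radii gives $\fm(B_s(x))\le Cs^j$. For $j<n$, \eqref{two}, Fubini's theorem and \eqref{dini} give
\[
\int\!\!\int_0^RD^j_\fm(x,s)\frac{\ud s}s\,\ud\fm\le C\int\!\!\int_0^RW(X,s)\frac{\ud s}s\,\ud\fm<\infty .
\]
So $E$ is $j$-rectifiable by Theorem \ref{AT}. For $j=n$ this is trivial.

Let $x\in E$ be a point with an approximate tangent plane $V$. For every $v\in V$ and $s_i\to0$ there are $x_i\in E$ with $(x_i-x)/s_i\to v$. Since $K'$ is spacelike, the corresponding points $\cP_{X,s_i}(X_i)$ are bounded. By \eqref{star}, $V\subset V(\nu)$ for every tangent measure $\nu$ at $X$. As $\ud(\nu)\le j$, we get $X\in G$.

\emph{Step 3. $\cP^k(K\setminus G)=0$.} In case (H) this is Step 2. In case (V) we may assume $j\ge1$, and it suffices to show that each compact set $B\subset K\setminus G$ is null. By Step 2, every time slice of $B$ is $\HH^j$-null. For small $s$, choose a maximal disjoint family of balls $P_s(X_i)$ centered in $B$. Let $n_s$ be their number, and put
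\[
f_s(t)=s^j\#\{i:|t_i-t|<s^2\}.
\]
The points counted here form a spacelike set and have disjoint balls $B_s(x_i)$. So $f_s\le C(n)R^j$ by Lemma \ref{pack}.

Fix $t$ and $\kappa>0$. Cover the slice of $B$ at time $t$ by finitely many open parabolic balls of radii $\rho_l\le R/2$ with $\sum\rho_l^j<\kappa$. By compactness, they cover $\{X'\in B:|t'-t|\le s^2\}$ for small $s$. Lemma \ref{pack}, applied in each ball, gives $f_s(t)\le C(n)\kappa$. Thus $f_s\to0$ pointwise. By dominated convergence, $2s^kn_s=\int f_s\,\ud t\to0$. The balls $P_{2s}(X_i)$ cover $B$, so $\cP^k(B)=0$.

\emph{Step 4. Proof of (1).} For $X\in G$, let $\Pi_X=V_X\times\{0\}$ in case (H), and $\Pi_X=V_X\times\R$ in case (V). By Step 1, $\dist(X'-X,\Pi_X)=o(\|X'-X\|)$ as $X'\to X$ in $K$. Given $\eta$, split $G$ into countably many pieces as follows. On each piece, $V_X$ is within $\eta/2$ of a fixed space, and the above distance is at most $\frac\eta2\|X'-X\|$ up to a fixed radius that exceeds the diameter of the piece. Each piece is then an $\eta$-graph.

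In case (H), $G\subset\Sg^k_{\rm h}$. In case (V), let $\Gamma\subset G$ be a $\frac12$-graph over a vertical plane $\Pi$. The projection to $\Pi$ is bi-Lipschitz on $\Gamma$, and $\cP^k\llcorner\Pi$ is a multiple of Lebesgue measure. So almost every $X\in\Gamma$ projects to a point where the image of $\Gamma$ has outer density one with respect to parabolic balls. At such an $X$, for every $T>0$ and $s_i\to0$, there are $X_i\in\Gamma$ such that $\cP_{X,s_i}(X_i)$ is bounded and its time coordinate tends to $T$. By \eqref{star} and Lemma \ref{cone}(1), every tangent measure at $X$ is time independent on $\{t<T\}$. Since $T$ is arbitrary, $X\in\Sg^k_{\rm v}$. The sets $\Sg^k_{\rm h}$ and $\Sg^k_{\rm v}$ are disjoint, so (1) follows.

\emph{Step 5. Proof of (2) and (3).} For (2) we may assume $k<n$. Let $\mu'=\mu\llcorner\{t<t_0\}$ and $x\in\Sg^k(\mu,t_0)$. A tangent measure of $\mu'$ at $(x,t_0)$ has $\ud\le k<n$, so it is nonzero on $\{t<0\}$. It vanishes on $\{t>0\}$, so it is not static. Hence $\Sg^k(\mu,t_0)\times\{t_0\}\subset\Sg^k(\mu')\setminus\Sg^k_{\rm v}(\mu')$, and (2) follows from (1).

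For (3), suppose that $|t-t'|\le\eta^2\|X-X'\|^2$ on a set $E$, and let $E_t$ denote its slices. A subset of diameter $\rho$ occupies a time interval of length at most $\eta^2\rho^2$. The definition of Hausdorff measure and Fatou's lemma give
\[
\int^*\HH^{k-2}(E_t)\,\ud t\le C\eta^2\cP^k(E)\quad(k\ge2),\qquad\HH^{1/2}(\{t:E_t\ne\emptyset\})\le C\eta\,\cP^1(E).
\]
With $\eta=1$, this shows that null sets contribute nothing. A horizontally rectifiable set of finite measure splits, up to a null set, into disjoint relatively Borel subsets of horizontal $\eta$-graphs. Letting $\eta\to0$, we see that $\Sg^k_{\rm h}$ contributes nothing either. Finally, $\Sg^1_{\rm v}$ is empty, and for $k\ge2$ the slice of $\Sg^k_{\rm v}$ at time $t$ lies in $\Sg^{k-2}(\mu,t)$. Now apply (2).\qed

\subsection{Proof of Theorem \ref{regularity}}
We use two known facts about suitable and Chen--Struwe solutions.
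\begin{itemize}
\item[(R1)] There are $\va_0,c_0>0$, depending on $n$ and $\cN$, such that $\mu_u(P_r(X))\le\va_0r^n$ with $r\le1$ implies $r_u(X)\ge c_0r$. See \cite{CS89,Liu03} and \cite[Proposition 2.7]{FWWZ}.
\item[(R2)] Suppose that $\cN$ has no harmonic $2$-spheres. If $\mu_{u_i}\to\nu$ and $u_i\rightharpoonup w$ in $H^1_{\rm loc}$, then $\nu=\frac12|\na w|^2\ud x\ud t$. For Chen--Struwe solutions this follows from \cite[Proposition 4.1]{LW99} by a diagonal argument. For suitable solutions see \cite[Proposition 2.12]{FWWZ}.
\end{itemize}
Let $\mathcal C$ be the class of entire flows that are limits of $\mu_{u_i}$, for solutions $u_i$ on domains exhausting $\R^n\times\R$. It is closed under rescaling and under limits. Each $\nu\in\mathcal C$ comes with a map $w$ as in (R2). If some tangent measure of $\nu$ at $Y$ vanishes, then (R1) gives $\liminf r_{u_i}(Y)>0$, and $w$ is a smooth solution near $Y$.

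Put $k=n-q$. \emph{We claim that a self-similar $\nu\in\mathcal C$ vanishes if (i) it is static with $\ud(\nu)\ge k-1$, or (ii) $\ud(\nu)\ge k$.} By Remark \ref{inherit}, $w$ has the symmetries of $\nu$.

For (i), take a counterexample with maximal $\ud(\nu)$. By Lemma \ref{cone}(2) and maximality, its tangent measures vanish off $V(\nu)\times\R$. So $w$ is a $0$-homogeneous harmonic map of $\ell+1\le q+1$ variables, smooth away from the origin. If $\ell\ge2$, it is constant by hypothesis. If $\ell\le1$, it is constant because $w\in H^1_{\rm loc}$. Hence $\nu=0$.

For (ii), Lemma \ref{cone}(2) and (i) show that $w$ is smooth on $\{t<0\}$. So $\psi=w(\cdot,-1)$ is a map of $\ell\le q$ variables that is either constant or a quasi-harmonic $\ell$-sphere. The latter is excluded for $\ell\ge3$. For $\ell\le2$, the domain variation along $y$, which is justified by \eqref{growth}, gives
\[
\int_{\R^\ell}\big(\ell-2-\tfrac12|y|^2\big)|\na\psi|^2e^{-|y|^2/4}\,\ud y=0 .
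\]
So $\psi$ is constant in all cases, and $\nu=0$ on $\{t<0\}$. Then $\Phi_\nu^0(Y,R)=0$ for every $Y$ and all large $R$. By monotonicity, $\nu=0$. This proves the claim.

Next, there is $\va=\va(\Lambda,n,\cN)$ with the following property: if $X\in\overline P_1$, $s\le\va$, and $\mu_u$ is $(k+1,\va)$-symmetric or spatially $(k,\va)$-symmetric at $(X,s)$, then $r_u(X)\ge\va s$. Otherwise, counterexamples with $\va_i\to0$ give a limit $\nu\in\mathcal C$ of $T_{X_i,s_i}\mu_{u_i}$. By Lemma \ref{union} and the claim, its tangent measures at $0$ vanish. Then $\liminf r_{u_i}(X_i)/s_i>0$, a contradiction.

It follows that $\{X\in P_1:r_u(X)<\va r\}\subset\hS^k_{\va;r}$. The volume bound now follows from \eqref{vol2}. It implies the other two bounds, since $|\na u|\le1/r_u$. Finally, $\sing(u)\cap P_1\subset\hS^k_{\va;0}\subset\Sg^k\setminus\Sg^k_{\rm h}$, so Theorem \ref{main} gives vertical rectifiability.\qed

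\section{Proof of Theorem \ref{example}}\label{ex}
We build a flow that is self-similar for $t<0$ but only discretely self-similar for $t>0$, with one new singular point in each period. For a symmetric $2$-tensor $g$ on a manifold and a smooth map $u$ into it, define a covector field along $u$ by
\[
\cE_g(u)_A=g_{AB}(u)\pa_tu^B-\pa_i\big(g_{AB}(u)\pa_iu^B\big)+\tfrac12\pa_Ag_{BC}(u)\,\pa_iu^B\pa_iu^C .
\]
It is linear in $g$ and commutes with pull-backs of $g$. When $g$ is a metric, $\cE_g(u)=0$ is the harmonic map flow. For a function $F$ on the target,
\begin{equation}\label{product}
\cE_{Fg}(u)=F\,\cE_g(u)-\pa_i(F\circ u)\,g(\pa_iu,\cdot)+\tfrac12g(\pa_iu,\pa_iu)\,\ud F .
\end{equation}

\subsection{An isolated singularity}
For $p\ge3$, let $S_p\cong\Ss^p$ be the quotient of $(\R^p\times\R)\setminus\{0\}$ by parabolic dilations, and let $w_p$ be the quotient map. We construct an $O(p)$-invariant metric $g_p$ with $\cE_{g_p}(w_p)=0$.

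Away from the two poles, use the coordinates $\varsigma=t/|x|^2$ and $x/|x|$, and let $g_p=\alpha(\varsigma)\ud\varsigma^2+\beta(\varsigma)g_{\Ss^{p-1}}$. The angular part of the equation holds by symmetry. The remaining part is
\[
\tfrac{p-1}2\beta'=(2\varsigma^2\alpha)'-\big((2p-4)\varsigma+1\big)\alpha .
\]
Choose a smooth $\alpha>0$ with $\alpha=|\varsigma|^{-3}$ for large $|\varsigma|$ and $\int_\R((2p-4)\varsigma+1)\alpha\,\ud\varsigma=0$. Put
\[
\tfrac{p-1}2\beta(\varsigma)=2\varsigma^2\alpha(\varsigma)-\int_{-\infty}^\varsigma\big((2p-4)s+1\big)\alpha(s)\,\ud s .
\]
The integral is negative, so $\beta>0$. Near the poles, in the coordinate $y=x/\sqrt{|t|}$, we find
\[
g_p=4|\ud y|^2\pm\tfrac1{p-1}\big(|y|^2|\ud y|^2-(y\cdot\ud y)^2\big).
\]
So $g_p$ is a smooth metric on $S_p$.

\subsection{Breaking self-similarity for positive times}
Let $n_0=n-k=3+p$, so that $p\ge3$. Write points of $\R^{n_0}$ as $(x,z)\in\R^3\times\R^p$, and put $w=w_3(x,t)$ and $w'=w_p(z,t)$. For $t>0$ we use the coordinates $y=x/\sqrt t$ on $S_3$ and $y'=z/\sqrt t$ on $S_p$. Let $H(z,t)$ be the caloric extension of $|z|^{-1+\mathrm i}$. Define
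\[
\phi(y)=(1+|y|^2)^{-2}e^{-|y|^2/4},\qquad\Psi=\sqrt t\,\phi(y)H(z,t)\ \text{ for }t>0,\qquad\Psi=0\ \text{ for }t\le0 .
\]
The function $H$ is smooth on $\{t\ge0\}\setminus\{0\}$ and parabolically homogeneous of degree $-1+\mathrm i$. So $\Psi$ is bounded, and it is smooth off $Z_0=\{t=0,\ |x||z|=0\}$. For $t>0$, a direct computation gives
\[
(\pa_t-\Delta)\Psi=\mathcal V\Psi,\qquad\mathcal V=\frac{14t-10|x|^2}{(t+|x|^2)^2}.
\]
The functions $t|H|^2$ and $\mathcal V/|\na w|^2_{g_3}$ are dilation invariant and smooth up to $t=0$ away from $Z_0$. Hence there are a smooth function $c$ on $S_p$ and a smooth $O(3)$-invariant multiple $h_1$ of $g_3$ such that, for $t>0$,
\[
|\Psi|^2=c(w')\phi^2(y),\qquad h_1(\pa_iw,\pa_iw)=-\mathcal V .
\]

Consider $U=(w,w',\Psi)$, with values in $S_3\times S_p\times\mathbb C$. We also write $\Psi$ for the last coordinate of this target. We have $\cE_{|\ud\Psi|^2}(U)=\frac12\mathcal V\,\ud|\Psi|^2$. This cancels the last term of \eqref{product} for the tensor $|\Psi|^2h_1$. Since $w$ does not depend on $z$, for $t>0$ we get
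\[
\cE_{|\ud\Psi|^2+|\Psi|^2h_1}(U)=c(w')\big[\phi^2\cE_{h_1}(w)-\pa_i(\phi^2)\,h_1(\pa_iw,\cdot)\big]=c(w')\,t^{-1}F(|y|)\,\ud|y| .
\]
The last form follows from scaling and rotation invariance. Here $F$ is smooth and odd, and $F(r)$ and all its derivatives are $O(e^{-r^2/3})$. Define
\[
B(r)=r^{-3}e^{-r^2/4}\int_0^rs^3e^{s^2/4}F(s)\,\ud s,\qquad h_2=\frac{B(|y|)}{2|y|^2}\big(3(y\cdot\ud y)^2-|y|^2|\ud y|^2\big).
\]
The function $B(r)/r^2$ is smooth and even, and it decays rapidly with all its derivatives. So $h_2$ extends by zero to a smooth tensor on $S_3$. It is trace free in the coordinate $y$, and therefore
\[
h_2(\pa_iw,\pa_iw)=0,\qquad\cE_{h_2}(w)=-t^{-1}\big(B'+\tfrac3rB+\tfrac r2B\big)\ud|y|=-t^{-1}F(|y|)\,\ud|y| .
\]
By \eqref{product}, $\cE_{ch_2}(U)=c(w')\cE_{h_2}(w)$. Thus the tensor
\[
g=g_3+g_p+\va_1\big(|\ud\Psi|^2+|\Psi|^2h_1+c\,h_2\big)
\]
satisfies $\cE_g(U)=0$ for $t>0$. The terms with $\va_1$ contribute nothing for $t<0$, so the equation holds off $Z_0$. For small $\va_1>0$, $g$ is positive definite near the closure of the image of $U$. Finally, $\Psi=t^{\mathrm i/2}\phi(y)H(y',1)$ for $t>0$. Hence $U$ is invariant under the parabolic dilation $\mathcal D$ by the factor $e^{2\pi}$.

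\subsection{Inserting the singular points}
Let $X_j=(0,0,e^{4\pi j})$ for $j\in\mathbb Z$. The number $H(0,1)$ is a nonzero multiple of $\Gamma(\frac{p-1+\mathrm i}2)$, so it is nonzero. For small $\kappa>0$, let $\mathcal O$ be the open subset of the target where $|y|,|y'|<\kappa$, $\Psi\ne0$, and $\vartheta:=\arg(\Psi/H(y',1))\in(-\kappa,\kappa)$. On $\mathcal O$ define
\[
\Xi=(e^\vartheta y,\,e^\vartheta y',\,e^{2\vartheta}).
\]
Then $O=\Xi(\mathcal O)$ is a neighborhood of $X_0$, and $\Xi\circ U$ is the identity on $O$. Moreover, $U^{-1}(\mathcal O)$ is the disjoint union of the sets $\mathcal D^jO$.

Identify $S_{n_0}$ with the unit sphere in $\R^{n_0+1}$. Extend $g_{n_0}$ to a metric $g'$ on $\R^{n_0+1}$ that is a product near this sphere. Take $\chi\in C_0^\infty(O)$ with $\chi=1$ near $X_0$. Let $f=\chi\,w_{n_0}(\cdot-X_0)$ on $O$. Extend $f$ to be $\mathcal D$-invariant and zero outside $\bigcup_j\mathcal D^jO$. The sphere is totally geodesic, so on $O\setminus\{X_0\}$ we have
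\[
\cE_{g'}(f)=e:=\sum_Ae_A\,\ud f^A,\qquad e_A\in C_0^\infty(O\setminus\{X_0\}).
\]
Regard $e$ as a $1$-form on $O\times\R^{n_0+1}$, and put
\[
h_3=-e\otimes\ud t-\ud t\otimes e+\big(e(\pa_tf)-\pa_i(e(\pa_if))\big)\ud t^2 .
\]
The form $\ud t$ annihilates the spatial derivatives of the map $(\mathrm{id},f)$. So the definition of $\cE$ gives $\cE_{h_3}(\mathrm{id},f)=-e$.

Pull $h_3$ back by $\Xi\times\mathrm{id}$, and multiply it by a function in $C_0^\infty(\mathcal O)$ that equals $1$ near $U(\supp\chi)$. Call the result $h_4$. Then $u=(U,f)$ solves $\cE_{\bar g}(u)=0$ off the closed set $Z_1=Z_0\cup\{X_j:j\in\mathbb Z\}$, where
\[
\bar g=g+\va_2(g'+h_4).
\]
The tensor $h_4$ vanishes on pairs of vectors tangent to $\R^{n_0+1}$. Hence, for small $\va_2>0$, $\bar g$ is positive definite near the compact closure of the image of $u$. Replace $\mathbb C\times\R^{n_0+1}$ by a large torus, extend the metric from a neighborhood of this closure, and embed the result isometrically. This gives $\cN$.

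By homogeneity, $|\na u|^2+|\pa_tu|\le C\dist(\cdot,Z_1)^{-2}$. In bounded sets, $P_\rho(Z_1)$ has volume $O(\rho^5)$. So $u\in H^1_{\rm loc}$. Cutting off test functions at distance $\rho$ from $Z_1$ produces errors $O(\rho^{-4}\rho^5)$ in \eqref{E}, \eqref{S} and the weak form of \eqref{flow}. Hence $u$ is a suitable solution.

\subsection{The quantitative stratum}
Let $\mu=\mu_u$, and let $\mathcal T$ be the closure of $\{T_{X_0,s}\mu:s>0\}$. By $\mathcal D$-invariance, $\mathcal T$ contains every $T_{X_j,s}\mu$. As $s\to0$, $T_{X_0,s}\mu$ tends to $\frac{\va_2}2|\na w_{n_0}|^2\ud x\ud z\ud t$. As $s\to\infty$, it subconverges to the measures $T_{0,s_0}\mu$ with $s_0\in[1,e^{2\pi}]$. So $\mathcal T$ is compact.

Each element of $\mathcal T$ has a continuous density on $P_\rho\cap\{t<0\}$ for some $\rho>0$. The set of points of $B_\rho$ at which this density blows up as $t\uparrow0$ is either $\{0\}$ or $\{|x||z|=0\}\cap B_\rho$. So on $P_1\cap\{t<0\}$, no element of $\mathcal T$ is time independent or invariant in a spatial direction.

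Now extend $u$ to $\R^{n_0}\times\R^k$ so that it is independent of the new variables. By compactness, there is $\va>0$ such that no extended element of $\mathcal T$ is within $\MM$-distance $\va$ of a self-similar measure with $\rD\ge k+1$. Therefore
\[
\{0\}\times B_1^k\times\{e^{4\pi j}\}\subset\Sg^k_{\va;0}\qquad\text{for every }j<0 .
\]
This gives $\cP^k(\Sg^k_{\va;0})=\infty$. The $r$-neighborhoods of the discs with $e^{2\pi j}\ge2r$ are disjoint, and each has volume at least $cr^{n+2-k}$. For small $r$ there are at least $c|\log r|$ of them.\qed

\end{document}
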